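\documentclass[a4paper,11pt]{amsart}

\title{Torsion-free groups with isomorphic integral group rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\gen}[1]{\langle #1 \rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}

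\begin{document}

\begin{abstract}
A torsion-free group need not be determined by its integral group ring.
\end{abstract}

\maketitle

\section{Introduction}

Two problems about $\Z[G]$ go back to Higman's thesis \cite{Higman40}.
The \emph{isomorphism problem} asks whether the ring determines the group, and the \emph{unit conjecture} predicts that for torsion-free $G$ the only units are the elements $\pm g$.
The second would settle the first for torsion-free groups, since $G$ could be read off from the units.
Hertweck answered the isomorphism problem in the negative for finite groups \cite{Hertweck01}, but to our knowledge the torsion-free case has remained open.

The unit conjecture was refuted first in positive characteristic \cite{Gardam21, Murray21}, then over $\mathbb{C}$ \cite{Gardam23}, and recently over $\Z$ \cite{ONeill26, BM26}.
The zero divisor conjecture is now also known to fail in positive characteristic \cite{OpenAI26, Ivanov26}.
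A non-trivial unit does not by itself supply a second, non-isomorphic group basis, however.
We show that such bases exist over $\Z$, and therefore over every coefficient ring.
The main work is to manufacture, from the single unit of \cite{BM26}, units that satisfy prescribed congruences and have a prescribed symmetry.

\section{The counterexample}

\begin{thm}
\label{thm:main}
There are finitely generated torsion-free groups $G_0 \not\cong G_1$ such that $\Z[G_0] \cong \Z[G_1]$.
\end{thm}

Call a group \emph{tame} if none of its non-trivial subgroups has Kazhdan's property (T).
Tame groups are torsion-free, and torsion-free amenable groups are tame.
The class is closed under subgroups and extensions, and under amalgamated products because a group with property (T) fixes a vertex of any tree on which it acts without inversions \cite{BHV08}.

Throughout, $Q$ is the alternating group $A_5$ and a \emph{$Q$-group} is a group on which $Q$ acts by automorphisms.
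A \emph{cocycle} in a $Q$-group $Z$ is a map $z \colon Q \to Z$ with $z_{qq'} = z_q \, q(z_{q'})$.
It is a \emph{coboundary} if $z_q = g \, q(g)^{-1}$ for some $g \in Z$, that is, if $Q_z = \{ z_q q \}$ is conjugate to $Q$ in $Z \rtimes Q$.

\begin{thm}
\label{thm:unit}
There are a finitely generated tame $Q$-group $Z$, a cocycle $z$ in $Z$ that is not a coboundary, and a unit $u \in \Z[Z]$ with $z_q = u \, q(u)^{-1}$ for all $q \in Q$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Gamma_0$ be a free group of rank $2$ mapping onto $Q$, and let $\Delta = Z \rtimes \Gamma_0$, a tame group.
Then $\Gamma_1 = \{ z_\gamma \gamma : \gamma \in \Gamma_0 \}$ is a subgroup that is not conjugate to $\Gamma_0$ in $\Delta$, although $\Gamma_1 = u \Gamma_0 u^{-1}$.
Let $\Lambda$ and $\Lambda'$ be copies of the level $3$ congruence subgroup of $\mathrm{SL}_3(\Z)$, and set
\[
G_i = (\Lambda \times \Gamma_0) *_{\Gamma_0} \Delta *_{\Gamma_i} (\Gamma_i \times \Lambda'), \qquad i = 0, 1.
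\]
These groups are finitely generated and torsion-free.
Fixing $\Delta$ and $\Lambda$ and sending $\lambda' \in \Lambda'$ to $u \lambda' u^{-1}$ defines a ring homomorphism $\Z[G_1] \to \Z[G_0]$, whose inverse is defined in the same way with $u^{-1}$.

Consider a subgroup of $G_i$ isomorphic to $\Lambda$.
It has property (T), so it fixes exactly one vertex of the Bass--Serre tree and is conjugate into $\Lambda$ or $\Lambda'$.
Its centralizer in that factor is trivial: otherwise, $\Lambda$ being centreless, $\Lambda$ would contain $\Lambda \times \Z$, which has larger cohomological dimension.
Its centralizer in $G_i$ fixes the same vertex, so it is a conjugate of $\Gamma_0$ or of $\Gamma_i$, respectively.
Thus the centralizers of subgroups isomorphic to $\Lambda$ form one conjugacy class in $G_0$.
They form two classes in $G_1$, because $G_1$ retracts onto $\Delta$.
\end{proof}

\begin{cor}
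We have $K[G_0] \cong K[G_1]$ for every commutative ring $K$.
In particular, the isomorphism problem for torsion-free groups has a negative answer over every field. \qed
\end{cor}

\begin{rmk}
The maps $g \mapsto z_q \, q(g)$ permute the support of $u$, preserve coefficients and have no common fixed point.
As $u$ has augmentation $\pm 1$, this would be impossible if $Q$ were a $p$-group.
For rings of finite groups, the use of a unit to twist a group construction goes back to Mazur \cite{Mazur95}, and integrally equivalent copies of $A_5$ appear in work of Scott \cite{Scott93}.
\end{rmk}

The rest of the paper proves Theorem~\ref{thm:unit}.
Section~\ref{sec:cocycle} reduces it to moving one generator of a torsion module to another by an invariant unit.
Section~\ref{sec:units} constructs units with prescribed congruences, and Section~\ref{sec:solution} makes them invariant and finishes the proof.

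We use the following notation.
A \emph{lattice} is a finitely generated free abelian group, written multiplicatively.
For $N \trianglelefteq G$, the kernel of $\Z[G] \to \Z[G/N]$ is $\omega(N)$.
The anti-involution extending $g \mapsto g^{-1}$ is $^*$, and $\tr x = \sum_{q \in Q} q(x)$.
If $L$ is a normal lattice of finite index in $G$ and $f \in \Z[G]$, then $\det f \in \Z[L]$ is the determinant of left multiplication by $f$ on the free right $\Z[L]$-module $\Z[G]$.
It is central and, by Cayley--Hamilton, divisible by $f$.
Finally $[v,w] = vwv^{-1}w^{-1}$, so that
\begin{equation}
\label{eq:comm}
[v,w] - 1 = \big( (v-1)(w-1) - (w-1)(v-1) \big) v^{-1} w^{-1}.
\end{equation}

\section{Finding the cocycle}
\label{sec:cocycle}

Let $Z$ be a $Q$-group and $R = \Z[Z]$.
We view modules over $Z \rtimes Q$ as right $R$-modules with a $Q$-action satisfying $q(mr) = q(m) q(r)$.
For a cocycle $z$, let $R_z$ be $R$ with $q$ acting by $r \mapsto z_q \, q(r)$.
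A unit as in Theorem~\ref{thm:unit} is the same thing as an isomorphism $R \cong R_z$.

\begin{prop}
\label{prop:cocycle}
There are a torsion-free $Q$-group $Z$ with an invariant normal lattice $L$ of finite index, a cocycle $z$, and invariant elements $c, d, \nu$ of $R = \Z[Z]$ such that, with $M = R/dR$:
\begin{enumerate}
\item $Z \rtimes Q$ acts on a finite set $\Omega$, with $L$ acting trivially, so that $Q$ and $Q_z$ have different numbers of fixed points;
\item $d - 1$ lies in $\omega(L)$ and in $\tr R$;
\item the kernel of $R \to M$, $r \mapsto cr$, is isomorphic to $R_z$;
\item each of $(c, \nu)$ and $(1, \nu)$ generates $M \oplus M$ over $R$.
\end{enumerate}
\end{prop}

The proof occupies this section.

\subsection*{The groups}

\begin{lem}
\label{lem:cover}
Every finite $Q$-group $G$ is an equivariant quotient of a torsion-free $Q$-group $\tilde G$ by a lattice $W$ that is a free $\Z[Q]$-module.
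Every cocycle in $G$ lifts to $\tilde G$, and the lift is a coboundary on each subgroup of $Q$ on which the original is.
If $G$ is perfect, we can instead take $\tilde G$ perfect and $W$ projective.
\end{lem}

\begin{proof}
Let $W = \bigoplus_J \Z[(G \rtimes Q)/J]$, summed over the subgroups $J \leq G$ of prime order.
By Shapiro's lemma, generators of the groups $H^2(J, \Z)$ define an extension of $G \rtimes Q$ by $W$ that splits over no $J$.
So the preimage $\tilde G$ of $G$ is torsion-free.
The module $W$ is free over every complement to $G$, so $H^1$ and $H^2$ vanish on the complements and their subgroups.
This gives the action of $Q$ and the statements on cocycles.

Suppose $G$ is perfect, and let $W_0$ be the kernel of the map from $W$ to its $G$-coinvariants.
The coinvariants are a sum of copies of $\Z[Q]$, and $H^2(G \rtimes Q, \Z[Q]) = H^2(G, \Z) = 0$.
Hence our class comes from $W_0$, which is projective over every complement.
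As $\omega(G)^2 = \omega(G)$, the $G$-coinvariants of $W_0$ vanish, so the new $\tilde G$ is perfect.
\end{proof}

For $p = 2, 3, 5$ the normalizer $N_p$ of a Sylow $p$-subgroup of $Q$ is a Frobenius group, namely $A_4$, $S_3$, $D_{10}$.
Its complement $K_p$ has order $3$, $2$, $2$.
Consider the $81$-point $Q$-sets
\[
\{\mathrm{pt}\} \sqcup \bigsqcup_p Q/K_p \qquad \text{and} \qquad Q \sqcup \bigsqcup_p Q/N_p,
\]
familiar from \cite{FR59}.
In both, a subgroup of order $2$ fixes $5$ points, a subgroup of order $3$ fixes $3$ points, and any other non-trivial proper subgroup fixes one point.
So they are isomorphic over every proper subgroup, while only the first has a point fixed by $Q$.

Doubling them gives $\rho_0, \rho_1 \colon Q \to G = \mathrm{Alt}(162)$ that are conjugate on every proper subgroup.
Let $Q$ act on $G$ by conjugation through $\rho_0$, let $H = \tilde G$ be perfect, and let $z$ lift the cocycle $\rho_1(q) \rho_0(q)^{-1}$.
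Thus $z$ is a coboundary on each $N_p$.

For a large prime $\ell$, let $\Sigma = \F_\ell[Q]$ and
\[
N = H^\Sigma, \qquad Z = N \rtimes \Z^Q, \qquad \Pi = Z \rtimes Q.
\]
Here $\Z^Q$ translates $\Sigma$, and $Q$ acts by $q(h)_\sigma = q(h_{q^{-1}\sigma})$.
We place $H$, and with it $z$, in the coordinate $0$.
Let $L$ be the product of the copies of the lattice of $H$ with $\ell \Z^Q$.
The wreath product action on $\Omega = \{1, \dots, 162\} \times \Sigma$ satisfies (1), since $Q_z$ has two fixed points fewer than $Q$.

Write $R = \Z[Z]$, $A = R^Q$ and $I = \tr \omega(N)$, an ideal of $A$.
Both $R$ and $A$ are finite modules over the finitely generated central subring $C = \Z[L]^\Pi$.
Since $N$ is perfect, $\omega(N)^2 = \omega(N)$.
Let $\hat Q = \sum_q q \in \Z[\Pi]$.

\begin{lem}
\label{lem:size}
The following hold for large $\ell$.
Let $k$ be an algebraic closure of the residue field of $\fp \in \Spec C$.
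\begin{enumerate}
\item[(a)] If $N$ acts non-trivially on a simple $k \otimes_C \Z[\Pi]$-module $V$, then $\dim \tr V \geq \dim C/\fp + 2$.
\item[(b)] If $U$ is a simple right $k \otimes_C A$-module with $UI \neq 0$, then $\dim U \geq \dim C/\fp + 2$.
\item[(c)] $\omega(N)$ lies in the ideal of $\Z[\Pi]$ generated by $\hat Q$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Over $N$, the module $V$ is a sum of conjugates of a tensor product $\bigotimes_\sigma V_\sigma$ of simple $H$-modules.
Let $J = \{\sigma : V_\sigma \text{ is non-trivial}\}$ be its support and $j = |J| \geq 1$.
If the lattice of $H$ has rank $r$, then $\dim C/\fp \leq jr + 61$.

Suppose $j \leq \ell$.
Each $q \neq 1$ fixes $J + \sigma$ for at most $j \ell^{30}$ of the $\ell^{60}$ elements $\sigma$, and each translate of $J$ arises from at most $j$ elements.
So the supports of the constituents include at least $(\ell^{60} - 59 j \ell^{30})/(60j)$ free $Q$-orbits.
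Each contributes at least $1$ to $\dim \tr V$, which suffices.

Suppose $j > \ell$.
After translating, some $\sigma \in J$ has a free $Q$-orbit.
Non-trivial $V_{\sigma'}$ have dimension at least $2$, as $H$ is perfect.
By the density theorem there is $a \in k[H]$, placed in coordinate $\sigma$, that fixes a non-zero vector of $V_\sigma$ and such that $q(a)$ has non-zero kernel on $V_{q\sigma}$ for all $q \neq 1$.
Then $\prod_{q \neq 1} (a - q(a))$ has rank at least $2^{j-60}$.
This product is obtained from $\hat Q$ by applying the $59$ operations $y \mapsto ya - q(a) y$, so it is a sum of $2^{59}$ terms $x \hat Q x'$.
Hence $\dim \tr V \geq 2^{j - 119}$, which suffices.

(b) The $\Pi$-module $U \otimes_A R$ is finite-dimensional and its trace lies in $U \otimes 1$.
The map $x \otimes r \mapsto x \tr r$ shows that $N$ acts on it non-trivially.
Being perfect, $N$ acts non-trivially on a composition factor, and (a) applies.

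(c) By (a), $\omega(N)$ maps into the Jacobson radical of $\Z[\Pi]/(\hat Q)$.
This radical is nilpotent, as the ring is a finite $C$-module, while $\omega(N)$ is idempotent.
\end{proof}

\subsection*{A stable isomorphism}

\begin{lem}
\label{lem:stable}
For some $k$ there is a right invertible $k \times (k+1)$ matrix over $A$, congruent to $(0 \mid 1_k)$ modulo $I$, whose kernel on $R^{k+1}$ is isomorphic to $R_z$.
\end{lem}

\begin{proof}
Let $\psi \colon \Z \oplus \bigoplus_p \Z[Q/K_p] \to \bigoplus_p \Z[Q/N_p]$ send $1$ to the sum of all cosets and be the natural projection on each other summand.
Restrict to a Sylow $p$-subgroup.
It acts freely on $Q/K_p$ and on all but one point of $Q/N_p$.
For $p' \neq p$ the map $Q/K_{p'} \to Q/N_{p'}$ is a bijection on points with non-trivial stabilizer, because $N_{p'}$ is Frobenius.
So $\psi$ is an isomorphism on Tate cohomology.

Add a free module to the source to make $\psi$ onto.
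The kernel is cohomologically trivial, hence projective and a direct summand \cite[Chapter~VI]{Brown82}.
It is stably free since $\tilde K_0(\Z[A_5]) = 0$ \cite{EH79}.
We obtain an isomorphism $\phi \colon \Z \oplus \cY \to \cX$, where $\cY$ and $\cX$ are $\bigoplus_p \Z[Q/K_p]$ and $\bigoplus_p \Z[Q/N_p]$ plus free modules.
Extending $\psi$ by zero, $\phi - \psi$ factors through a free module and so is the trace of a linear map.

Write $z_q = g_p \, q(g_p)^{-1}$ on $N_p$, with $g_p \in H$.
For $J \leq N_p$, left multiplication by $g_p^{-1}$ induces an isomorphism $\Z[Q/J] \otimes R_z \to \Z[Q/J] \otimes R$.
Use $g_p$ for both $K_p$ and $N_p$.
This gives isomorphisms $\gamma \colon \cY \otimes R_z \to \cY \otimes R$ and $\gamma \colon \cX \otimes R_z \to \cX \otimes R$ that commute with $\psi|_\cY$.
The isomorphism
\[
(1 \oplus \gamma) \, \phi^{-1} \gamma^{-1} \phi \colon R \oplus (\cY \otimes R) \longrightarrow R_z \oplus (\cY \otimes R)
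\]
is therefore the identity modulo $\omega(N)$, and on $\cY \otimes R$ it is the inclusion modulo traces of $R$-linear maps.
Its second component $(c, d)$ is a split surjection with kernel $R_z$, and $d - 1 = \tr y$ for a matrix $y$ over $R$.
The quotient $Z \to Z/N$ splits equivariantly, so after subtracting from $y$ its image modulo $\omega(N)$ we may assume that its entries lie in $\omega(N)$.

By Lemma~\ref{lem:size}(c) and idempotence, each entry is $\sum_i a_i \hat Q b_i$ with $a_i, b_i \in \omega(N)$.
That is, $\sum_i a_i \, q(b_i)$ equals the entry for $q = 1$ and vanishes otherwise.
If the entry sits at the matrix unit $e e'^{\vee}$, its contribution to $\tr y$ is thus $\sum_i \tr(e a_i) \tr(b_i e'^{\vee})$.
Hence $d = 1 + \iota \pi$ for equivariant maps $\pi \colon \cY \otimes R \to R^k$ and $\iota \colon R^k \to \cY \otimes R$ such that $\pi \iota$ and $\pi c$ have entries in $I$.

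We take the matrix $(\pi c \mid 1 + \pi \iota)$.
If $cs + dt = 1$, then $(1 + \pi\iota)(1 - \pi t \iota) - \pi c s \iota = 1$, so it is right invertible.
The map $(x, y) \mapsto (x, \pi y)$ identifies $\ker(c,d)$ with its kernel, with inverse $(x, w) \mapsto (x, -cx - \iota w)$.
\end{proof}

\subsection*{General position}

We use the following case of \cite[Theorem~2.1]{GLL15}.
Let $Y \subseteq \mathbb{A}^n_C$ be closed of dimension less than $n$, and suppose that each fibre over $\Spec C$ has a rational point outside $Y$.
Then some section avoids $Y$.
A row over $A$ is \emph{unimodular} if it is right invertible.

\begin{lem}
\label{lem:general}
Let $J \subseteq I$ be an ideal of $A$.
\begin{enumerate}
\item[(a)] If $(a_0, \dots, a_k)$ is unimodular, $k \geq 2$ and $a_k \equiv 1 \bmod J$, then $(a_i + a_0 r_i)_{1 \leq i \leq k}$ is unimodular for some $r_i \in J$.
\item[(b)] If $(c, d)$ is unimodular and $d \equiv 1 \bmod J$, there are $r, \nu \in J$ such that, with $d' = d + cr$, each of $(c, \nu)$ and $(1, \nu)$ generates $(A/d'A)^2$.
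We may also require $d'$ to be invertible modulo finitely many given maximal ideals of $C$.
\end{enumerate}
\end{lem}

\begin{proof}
Generators of the $C$-module $J$ parametrize the choices by an affine space $\mathbb{A}^n_C$, and the bad choices form a closed set $Y$, the support of a cokernel.
Each fibre has a good rational point, because semisimple algebras have stable rank one; in (b) this makes $d'$ invertible.
Over $\fp$, badness is witnessed by vectors in one of the finitely many simple modules $U$ of Lemma~\ref{lem:size}(b).
Necessarily $UJ \neq 0$, so $J$ spans $\mathrm{End}(U)$.
Let $m = \dim U$.
It suffices to show that $U$ accounts for a subset of the fibre of codimension at least $m$, since then $\dim Y < n$ by Lemma~\ref{lem:size}(b).

In (a) a witness is $\xi \neq 0$ killed by all $a_i + a_0 r_i$.
Then $\xi a_0 \neq 0$, so there are $km$ conditions against $m - 1$ parameters for $\xi$.

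In (b) a witness is a non-zero pair with $\xi_1 d' = \xi_2 d' = 0$ and $\xi_1 c + \xi_2 \nu = 0$ (or $\xi_1 + \xi_2 \nu = 0$).
Since $c$ is injective on the kernel of $d'$, we have $\xi_2 \neq 0$.
If the $\xi_i$ are independent, so are the $\xi_i c$, and there are $3m$ conditions against $2m - 1$ parameters.
If they are dependent, there are $2m$ conditions against $m$ parameters.
The last requirement adds to $Y$ finitely many proper closed subsets of closed fibres.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cocycle}]
Column operations over $A$ preserve the isomorphism type of the kernel in Lemma~\ref{lem:stable}.
Suppose $k \geq 2$ and let $(a_0, \dots, a_k)$ be the last row.
By Lemma~\ref{lem:general}(a) we can make $(a_1, \dots, a_k)$ unimodular, and then arrange $a_0 = 1 - a_k$, using coefficients in $I$.
Add column $0$ to column $k$, clear the rest of the row, and subtract column $0$ from column $k$.
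The combined operation is trivial modulo $I$ and makes the last row $(0, \dots, 0, 1)$, so we can delete the last row and column.
By induction we reach a unimodular row $(c, d) \equiv (0, 1) \bmod I$ with kernel $R_z$.

Next we arrange $d \equiv 1$ modulo $\fb = A \cap \omega(L)$.
The ring $\bar A = A/\fb$ is an order in the semisimple algebra $\Q[Z/L]^Q$.
The simple factors of $\Q \bar I$ have degree at least $3$ by Lemma~\ref{lem:size}(b).
For all primes $p$ outside a non-empty finite set, $\bar I \otimes \Z_p$ is a direct factor of $\bar A \otimes \Z_p$ and a product of matrix rings $M_n(\mathcal{O})$ over discrete valuation rings.
By Lemma~\ref{lem:general}(b) we may assume that $\bar M = \bar A/d\bar A$ is finite, of order prime to the exceptional primes, and that $\bar M^2$ is cyclic.
A generator of the $M_n(\mathcal{O})$-part of $\bar M$ is then a generating $n$-tuple of an $\mathcal{O}$-module that needs at most $n/2$ generators, and $\mathrm{SL}_n(\mathcal{O})$ is transitive on such tuples.
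Strong approximation holds for the norm one group of a central simple algebra of degree at least $3$ \cite[Theorem~7.12]{PR94}.
It gives a unit $v$ with $v^{\pm 1} \in 1 + \bar I$ and $cv \equiv 1 \bmod d \bar A$.

By Whitehead's lemma, $\mathrm{diag}(v, v^{-1})$ lifts to a product of elementary matrices over $A$ that is trivial modulo $I$.
Applying it, we may assume $c \equiv 1 + dx \bmod \fb$ for some $x$.
Replace $c$ by $c - dx$ and then $d$ by $d + c(1-d)$.
Now $d \equiv 1$ modulo $I \cap \fb$, and Lemma~\ref{lem:general}(b) with $J = I \cap \fb$ gives (2) and (4).
As $\det d \neq 0$, the element $d$ is not a zero divisor, so the kernel of $(c,d)$ is the kernel in (3).
\end{proof}

\section{Units with prescribed congruences}
\label{sec:units}

Let $P = \langle a, b \mid b^{-1}a^2b = a^{-2},\ a^{-1}b^2a = b^{-2} \rangle$.
Bartholdi and Mikhailov \cite{BM26} give a unit $\eta \in \Z[P]$ that is non-trivial modulo every prime.
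Declare $a$ odd and $b$ even.
The even subgroup is poly-$\Z$, so its group algebras have only trivial units \cite{Higman40}.
Hence modulo every prime both $\eta$ and $\eta^{-1}$ have terms of both parities.
As in \cite{ONeill26, BM26}, our units will be commutators in which denominators cancel.

Fix a lattice $L$, and let $\fm$ range over the maximal ideals of $\Z[L]$.
For a lattice $F$, an \emph{$F$-group} is a tame group $K \geq F$ with a parity homomorphism $K \to \{\pm 1\}$, trivial on $F$, such that even elements centralize $F$ and odd elements invert it.
We let $K$ act on $L$ in the same way.
An element of $\Z[L \times F]$ is \emph{primitive} if it is non-zero modulo every $\fm$.

Write $w \in \Z[L \rtimes K]$ as $\sum_g w_g g$, with $w_g \in \Z[L \times F]$ and $g$ running over coset representatives for $F$.
Call $w$ \emph{generic} if for every $\fm$ there is $g \notin F$ with $w_g \not\equiv 0 \bmod \fm$.
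This makes sense also if the $w_g$ have primitive denominators, and in that generality we have two facts.
\begin{itemize}
\item The inverse of a generic unit is generic.
Otherwise, reducing the left coefficients in $w^{-1} w = 1$ modulo a suitable $\fm$ shows that $w$ is not generic.
\item If $v$ and $w$ are generic units for $K_1$ and $K_2$, then $[v, w]$ is generic for $K_1 *_F K_2$.
Indeed, the coefficient of a reduced word of length $4$ in $K_1/F * K_2/F$ is a product of four conjugated coefficients, which we can choose in turn to be non-zero modulo $\fm$.
\end{itemize}
Call $\sigma \in \Z[L \times F]$ \emph{accessible} if, for some $F$-group $K$, there is a generic unit of $\Z[L \rtimes K]$ congruent to $1$ modulo the central element $\sigma \sigma^*$.
Divisors of accessible elements are accessible, and so are products, by \eqref{eq:comm}.
Accessibility with respect to a lattice containing $F$ implies accessibility with respect to $F$.

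\begin{lem}
\label{lem:accessible}
If $k \geq 1$, the elements $x_1, \dots, x_k$ are part of a basis of $F$, and $\tau \in \Z[L]$, then $\sigma = \pm x_1 \pm \dots \pm x_k + \tau$ is accessible.
\end{lem}

\begin{proof}
\emph{Binomials.}
Let $m \in L \times F$ with $m \notin L$, and let $K = F \rtimes P$.
Multiplying the odd elements of $P$ by $m$ is a homomorphism $P \to L \rtimes K$.
If $\eta_-$ is the odd part of $\eta$, it follows that $1 + (m - 1) \eta_- \eta^{-1}$ is a unit.
It is generic because $\eta_- \eta^{-1}$ is not a scalar modulo any prime.
The commutator of two copies shows that $1 - m$ is accessible.

\emph{Odd parts.}
Let $F' = F \sqcup Ft$ be a lattice and $h = a + \sigma t$ with $a, \sigma \in \Z[L \times F]$.
Suppose that $\sigma$ and $D = (a + \sigma t)(a - \sigma t)$ are primitive and that $D$ is accessible.
We claim that $\sigma$ is accessible.
Let $t$ and $t'$ be the two copies of $t$ in $K_1 = F' *_F F'$, where every element is even, and let $h' = a^* + \sigma^* t'^{-1}$.
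With the denominator $DD^*$ allowed, $h$ and $h'$ are generic units.
So is $v = [h, h']$, and $v^{\pm 1} - 1$ is a multiple of $\sigma\sigma^*/DD^*$.
Take a generic unit $w \equiv 1 \bmod (DD^*)^2$ for some $K_2$.
By \eqref{eq:comm}, the commutators $[v, w]^{\pm 1}$ have no denominators and are congruent to $1$ modulo $\sigma \sigma^*$.

\emph{Induction.}
Write $\tau$ as a sum of $j$ elements of $\pm L$.
If $k + j \leq 2$, then $\sigma$ divides a binomial as above.
In general, write $\sigma = z_1 - z_2$ and adjoin a new basis element $t$.
Then
\[
(t + z_1)(t - z_2) = (t^2 - z_1 z_2) + \sigma t,
\]
so by the claim, applied to $F \times \gen{t^2}$, it suffices that the four elements $t \pm z_i$ be accessible.
If $j \geq 1$, take for $z_1$ one term of $\tau$; this reduces us to binomials and to smaller $j$.
If $j = 0$ and $k \geq 4$, split $\sigma$ as evenly as possible; this reduces $k$.
There remains, up to sign and order, $\sigma = x_1 + x_2 \pm x_3$.
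Adjoin $t$ with $t^2 = x_2/x_1$ and take
\[
h = (t^{-1} + 1 + t)(1 \pm x_3 x_1^{-1} t^{-1}).
\]
Its odd part is $x_2^{-1} \sigma t$, and $D$ divides $(1 - t^6)(1 - x_3^2 x_1^{-2} t^{-2})$.
\end{proof}

The next lemma will be used twice to get rid of auxiliary variables.

\begin{lem}
\label{lem:remove}
Let $\fm$ be a maximal ideal of $\Z[L]$, let $U$ be a lattice and let $e \geq 2$.
Let $\fa$ be an ideal of $\Z[L \times U]$ that is non-zero modulo $\fm$, and suppose:
\begin{enumerate}
\item[(i)] for each $u \in U \setminus U^e$ there is a homomorphism $\psi \colon U \to L$ with $\psi(u) \not\equiv 1 \bmod \fm$ such that $\fa$ is stable under the substitution $x \mapsto x \psi(x)$, $x \in U$;
\item[(ii)] if $\fa$ contains the image of $\delta$ under the substitution $x \mapsto x^e$, $x \in U$, then it contains $\delta$.
\end{enumerate}
Then $\fa \cap \Z[L] \not\subseteq \fm$.
\end{lem}

\begin{proof}
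Take $\delta = \sum_u \delta_u u \in \fa$ with $\delta_1 \notin \fm$.
If $u \notin U^e$ occurs in $\delta$, apply the substitution in (i) and subtract $\psi(u) \delta$.
This removes $u$, introduces no new term, and multiplies $\delta_1$ by $1 - \psi(u) \notin \fm$.
Once the support lies in $U^e$, apply (ii).
After finitely many rounds only the constant term is left.
\end{proof}

\begin{prop}
\label{prop:derivative}
Let the infinite cyclic group $\gen{g}$ act on $L$ by an automorphism $\phi$ of finite order, and let $T \in \Z[L]$ be fixed by $\phi$ and $^*$.
Call a tame group \emph{suitable} if it contains $L$ as a normal subgroup and acts on it through $\pm\gen{\phi}$.
Consider those $\theta \in \Z[L]$ for which the group ring of some suitable group containing $L \rtimes \gen{g}$ has a unit congruent to
\[
1 + T \theta g \pmod{T^2}.
\]
They form an ideal, which lies in no maximal ideal $\fm$ modulo which $L$ is non-trivial.
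\end{prop}

\begin{proof}
Say that $\gamma$ \emph{occurs} if there is a unit congruent to $1 + T\gamma$ modulo $T^2$.
In a given suitable group, the elements that occur form an additive group that is stable under conjugation by units.
Amalgams of suitable groups over a common subgroup containing $L$ are suitable, and $g \mapsto lg$ is an automorphism of $L \rtimes \gen{g}$ for $l \in L$.
So the $\theta$ form an ideal.
Now fix $\fm$.

\emph{An element that occurs.}
Choose $n \geq 3$ with $\phi^n = 1$, and let $F = \gen{y}$ and $D = 1 - T^n y$.
By Lemma~\ref{lem:accessible} there is a generic unit $w \equiv 1 \bmod DD^*$ for some $F$-group $K_0$.
Give $P \times P$ the parity of its first factor and set
\[
K_1 = K_0 *_F \big( F \rtimes (P \times P) \big), \qquad K = K_1 *_F \gen{t}, \qquad t^n = y,
\]
with $t$ acting on $L$ as $\phi$.
The element $1 - Tt$ divides $D$, so $[w, 1 - Tt]$ is a unit of $\Z[L \rtimes K]$ by \eqref{eq:comm}.
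It shows that $t - wtw^{-1}$ occurs.
With $\xi = \eta \otimes \eta$, so does
\[
\gamma = \xi (t - w t w^{-1}) \xi^{-1} = \sum_{k \in K} \gamma_k k, \qquad \gamma_k \in \Z[L],
\]
whose support lies in $K_1 t K_1$.

Consider cosets $p_1 g_1 t g_2 p_2 F$ with $p_i \in P \times P$ and $g_i \in K_0 \setminus F$.
The coefficient of such a coset is, up to sign, a product of conjugated coefficients of $\xi$, $w$, $w^{-1}$ and $\xi^{-1}$.
We choose these in turn to be non-zero modulo $\fm$.
Modulo any prime, $\xi^{-1}$ has at least two terms of each parity, so we can also arrange that $p_1 g_1 g_2 p_2$ is even and $p_2 p_1 \neq 1$.
Pick $k_1$ in this coset with $\gamma_{k_1} \notin \fm$.
It acts on $L$ as $\phi$, centralizes $F$, and has cyclically reduced length $2$ in $K/F = K_1/F * \Z/n$.

No non-trivial power of $k_1$ is a power of another element $k$ of the support.
For if $k_1^j = k^i$ with $j \neq 0$, then in the free product $k$ also has cyclically reduced length $2$, whence $i = \pm j$ and $k^{\pm 1} \equiv k_1 \bmod F$.
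The map to $\Z/n$ rules out the minus sign, and then $k = k_1$ because $k_1$ centralizes $F$.

\emph{Isolating one term.}
We adapt an idea from the study of augmentation ideals in \cite{BHPS76}.
Enlarge $K$ to $\big( \bigoplus_k \Z[K/\gen{k}] \big) \rtimes K$, where $k \neq k_1$ runs over the support of $\gamma$ and the new normal subgroup centralizes $L$.
Let $a_k$ be the base coset in the $k$th summand, and $c_k = [a_k, k_1]$.
The operation $\gamma \mapsto \gamma - a_k \gamma a_k^{-1}$ removes the term at $k$ and multiplies the term at $k_1$ by $1 - c_k$.
Therefore
\[
\gamma_{k_1} \prod_k (1 - c_k) \cdot k_1
\]
occurs.
Let $U$ be the lattice with basis $(c_k)$.
By the previous paragraph, $L$, $U$ and $k_1$ generate a copy of $Y = (L \times U^{(\Z)}) \rtimes \gen{g}$, where $g = k_1$ shifts the copies of $U$.

\emph{Removing $U$.}
Let $\fa$ be the set of $\delta \in \Z[L \times U]$ such that $\delta g$ occurs in some suitable group containing $Y$.
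As before it is an ideal, and we have just seen that it is non-zero modulo $\fm$.
For any $\psi \colon U \to L$, the substitution $x \mapsto x\psi(x)$ extends to an automorphism of $Y$ fixing $L$ and $g$.
Also, replacing $U$ by $U^e$ gives a subgroup isomorphic to $Y$.
So Lemma~\ref{lem:remove} applies, with $e$ the order modulo $\fm$ of some $l \in L$ with $l \not\equiv 1$.
\end{proof}

\section{Finding the solution}
\label{sec:solution}

We return to the data of Proposition~\ref{prop:cocycle}.
Let $S \in \Z[L]$ be the product of $\det d$ and $(\det d)^*$.
Then $S$ is central, fixed by $Q$ and by $^*$, has augmentation $1$, and annihilates $M$.

We make room by adding copies of $Z$.
Let $\cI = \{0\} \sqcup (Q \times \{1,2,3\})$, on which $Q$ acts freely away from $0$, and abbreviate $(1, j)$ to $j$.
Let $\mathfrak{S}$ be the cover of $\mathrm{Sym}(\cI)$ from Lemma~\ref{lem:cover}, and set
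\[
Z^\flat = Z^{\cI} \rtimes \mathfrak{S}.
\]
This is a torsion-free virtually abelian $Q$-group, and we identify $Z$ with its coordinate $0$.
The copies $L_i$ of $L$, together with the lattice of $\mathfrak{S}$, form a normal lattice $\bL = L \times L'$ of finite index.
Here $L = L_0$ and $L'$, the product of the other factors, centralizes $Z$.

Let $S_i \in \Z[L_i]$ be the copies of $S$, and set
\[
X = \prod_{i \in \cI} S_i, \qquad E_i = X/S_i.
\]
Let $\phi$ be the automorphism of $\bL$ of order $3$ that shifts each $L_{(q,j)}$ to $L_{(q,j-1)}$, with $j$ read modulo $3$, and fixes the other factors.
Let $\Psi$ be the finite group of automorphisms of $\bL$ generated by $Z^\flat$, $Q$, $\phi$ and inversion.
Say that an element has \emph{row} $i$ if it is a multiple $E_i x$, and \emph{column} $i$ if it is a multiple $x E_i$.
As $X$ divides $E_i E_j$ for $i \neq j$, a product vanishes modulo $X$ when the column of its first factor differs from the row of its second.

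Let $g$ generate an infinite cyclic group that is fixed by $Q$ and acts on $\bL$ as $\phi$, and let $s = g^2$.
Thus $E_1 g = g E_2$, $E_2 g = g E_3$ and $E_1 s = s E_3$.
Fix a maximal ideal $\fm$ of $\Z[\bL]$ that contains $S$ and modulo which $L'$ is trivial.
As $S$ has augmentation $1$, the group $L$ is non-trivial modulo $\fm$, and $S_i \equiv 1 \bmod \fm$ for $i \neq 0$.

\subsection*{Invariant units}

\begin{prop}
\label{prop:invariant}
Let $T \in \Z[\bL]$ be $\Psi$-invariant with $T \equiv 1 \bmod X$.
There is a $\Psi$-invariant $\lambda \in \Z[\bL] \setminus \fm$ with the following property.
For each $\theta \in \lambda \Z[\bL]$ there is a tame $Q$-group $G \geq \bL \rtimes \gen{s}$, normalizing $\bL$ and acting on it through $\Psi$, such that $\Z[G]$ has a $Q$-invariant unit congruent to
\[
1 + T \tr(\theta E_1 s) \pmod{XT}.
\]
\end{prop}

\begin{proof}
\emph{A symmetrizing element.}
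Apply Lemma~\ref{lem:cover} to $Q$ acting on itself by conjugation.
We get a cover $B \to Q$ and a cocycle $b$ lifting $q \mapsto q^{-1}$.
Let $f = \sum_q b_q^{-1}$, so that $q(f) = f b_q$.
Since $\F_p[B]$ is a domain \cite{KLM88}, $\det f$ is non-zero modulo every prime.
So $f$ divides an element $\sigma$ of the group ring of the lattice of $B$ that is central, fixed by $Q$ and $^*$, and non-zero modulo every prime.

For any $Q$-group $Y$, let $B$ act on $Y$ through $Q$.
Then $Y \rtimes B$ is a $Q$-group, and $b_q \, q(y) \, b_q^{-1} = y$ for $y \in Y$.
Hence for \emph{every} $y \in \Z[Y]$ the element $f y f^{-1}$ is $Q$-invariant.
It has denominator $\sigma$, and equals $y$ if $y$ is invariant.
Take two copies $B_i$, $f_i$, $\sigma_i$ of these data, with lattices $W_i$, and let $W = W_1 \times W_2$.

Let $\fa$ be the set of $\theta \in \Z[\bL \times W]$ all of whose multiples have the property in the proposition, with $G$ required to contain $(\bL \rtimes \gen{s}) \times W$.
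Amalgamating groups and multiplying units shows that the property is additive, so $\fa$ is an ideal.
It contains $S_1$.
We will show that $\fa \cap \Z[\bL]$ lies in no $\Psi$-conjugate $\fm'$ of $\fm$.
Then we can take for $\lambda$ the product of the $\Psi$-conjugates of an element avoiding all of them.
We may assume $S_1 \in \fm'$.
Then $L_1$ is non-trivial modulo $\fm'$, and all other $L_i$ are trivial.

\emph{The ideal $\fa$ is non-zero modulo $\fm'$.}
Apply Proposition~\ref{prop:derivative} to the lattice $\bL \times W_2$, with $g$ centralizing $W_2$, and to the element $XT\sigma_2^2$.
It gives $\theta_1 \in \Z[\bL \times W_2]$, non-zero modulo $\fm'$, and a unit whose conjugate by $S_1$ lies in
\[
1 + T\sigma_2^2 \big( n_1 + X (\cdots) \big), \qquad n_1 = E_1 \theta_1 g S_1.
\]
This conjugate is again a unit, as $S_1$ divides $X$.
Amalgamate the $Q$-translates of the resulting group over $(\bL \rtimes \gen{g}) \times W_2$ to get a tame $Q$-group $Y_1$.
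Since $n_1$ has row $1$ and column $2$, the product of the translates of our unit is a unit $w_1 \in \Z[Y_1]$ with
\[
w_1^{\pm 1} \in 1 + T \sigma_2^2 \big( {\pm} \tr n_1 + X \Z[Y_1] \big).
\]
In the same way, using $W_1$, we get $w_2 \in \Z[Y_2]$ with $\sigma_1$ and $n_2 = E_2 \theta_2 g S_2$ in place of $\sigma_2$ and $n_1$.
We choose $\theta_2$ with $\phi(\theta_2)$ non-zero modulo $\fm'$.

Let $G$ be the amalgam of $Y_1 \rtimes B_1$ and $Y_2 \rtimes B_2$ over $(\bL \rtimes \gen{g}) \times W$.
The elements $X$, $T$, $\sigma_1$, $\sigma_2$ are central in $\Z[G]$.
The elements $v_i = f_i w_i f_i^{-1}$ are $Q$-invariant, and
\begin{align*}
v_1^{\pm 1} &\in 1 + T \sigma_2^2 \big( {\pm} \tr n_1 + X \sigma_1^{-1} \Z[G] \big), \\
v_2^{\pm 1} &\in 1 + T \sigma_1^2 \big( {\pm} \tr n_2 + X \sigma_2^{-1} \Z[G] \big).
\end{align*}
By \eqref{eq:comm} all denominators cancel in $[v_1, v_2]^{\pm 1}$.
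Comparing rows and columns, we find that this invariant unit of $\Z[G]$ satisfies
\[
[v_1, v_2] \equiv 1 + T^2 \sigma_1^2 \sigma_2^2 \tr(n_1 n_2) = 1 + T \tr(\theta E_1 s) \pmod{XT},
\]
where $\theta = T \sigma_1^2 \sigma_2^2 E_1 S_3^2 \theta_1 \phi(\theta_2)$ is non-zero modulo $\fm'$.
We are free to multiply $\theta_1$ by elements of $\bL \times W_2$ and $\theta_2$ by elements of $W_1$, so $\theta \in \fa$.

\emph{Removing $W$.}
Choose $l \in L_1$ of order $e \geq 2$ modulo $\fm'$.
The lattice $W$ has a basis permuted freely by $Q$.
For a basis element $x$, let $\psi \colon W \to \bL$ be the equivariant map that sends $x$ to $l \, \phi(l) \, \phi^2(l)$ and kills the other orbits.
Modulo $\fm'$ it sends $x$ to $l$ and every other basis element to $1$.
Its values commute with $s$, so $w \mapsto w\psi(w)$ is an equivariant automorphism of $(\bL \rtimes \gen{s}) \times W$ and preserves $\fa$.
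This gives (i) of Lemma~\ref{lem:remove}, and (ii) holds because $W^e \cong W$ equivariantly.
\end{proof}

\subsection*{Moving generators}

The group $Z^\flat \rtimes Q$ acts on $\Omega \times \cI$, with $\bL$ acting trivially.
As $Q$ acts freely on $\cI \setminus \{0\}$, the subgroups $Q$ and $Q_z$ still have different numbers of fixed points.
Call a tame $Q$-group $Z' \geq Z \times L'$ \emph{admissible} if the action of $(Z \times L') \rtimes Q$ on $\Omega \times \cI$ extends to $Z' \rtimes Q$.
In an admissible group $z$ is not a coboundary, and an amalgam of admissible groups over $Z \times L'$ is admissible.
Write $M' = M \otimes_R \Z[Z']$.

\begin{prop}
\label{prop:move}
Suppose $m_1, m_2 \in \tr M$ and $(m_1, m_2)$ generates $M \oplus M$.
Then for some admissible $Z'$ there is a $Q$-invariant unit $v \in \Z[Z']$ with $(m_1, m_2) v = (m_1 + m_2, m_2)$ in $M' \oplus M'$.
\end{prop}

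\begin{proof}
Write $n = (m_1, m_2)$ and $\mu = (m_2, 0)$.
Let $C_1$ be the subring of $\Z[\bL]$ fixed by $Z$ and $Q$.
Call $\delta \in C_1$ \emph{realized} if $nv = n + \mu\delta$ for an invariant unit $v$ over some admissible group.
Since $\delta$ commutes with $R$, the map $m \otimes x \mapsto m \otimes \delta x$ is an endomorphism of $M'$.
So $n + \mu\delta$ is the image of $n$ under an elementary automorphism of $M' \oplus M'$, and multiplying units adds the realized elements.
Let $\fd$ be the ideal of those $\delta \in C_1$ all of whose multiples are realized.
It contains $S$, and we must show that it contains $1$.

\emph{The ideal $\fd$ lies in no $\fm$ as above.}
Write $m_2 = \tr m_0$ and choose $r \in R$ with $nr = (m_0, 0)$.
Then $n \tr r = \mu$, and $\mu \, q(r) = 0$ for all $q$.
Let $\rho \in \mathfrak{S}$ lift the transposition of $0$ and $1$, and set
\[
y_1 = \tr(E_0 r \rho), \qquad y_2 = \tr(\rho^{-1} E_0).
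\]
The first has row $0$ and columns in the orbit of $1$, and the second has the reverse.
So $y_i^2 \equiv 0 \bmod X$.
The product $T$ of the $\Psi$-conjugates of the two elements $\det(1 - y_i^2)$ is congruent to $1$ modulo $X$, and $T (1 + y_i)^{-1}$ lies in $\Z[Z^\flat]$ and is congruent to $1 - y_i$.

Take $\lambda$ from Proposition~\ref{prop:invariant} for this $T$.
Given $\kappa \in C_1$, set
\[
x_1 = \tr(\lambda \rho^{-1} \kappa \rho E_1 s), \qquad x_2 = \tr(\lambda s^{-1} E_1).
\]
The proposition provides invariant units $v_i \equiv 1 + T x_i \bmod XT$; for $v_2$ we apply $^*$.
By amalgamating we may assume that they lie over the same group $G$.
The group $Z' = Z^\flat *_{\bL} G$ is admissible, as we can let $G$ act trivially on $\Omega \times \cI$.
Since $v_i \equiv 1 \bmod T$, conjugating $v_i$ by $1 + y_i$ gives an invariant unit of $\Z[Z']$.
Comparing rows and columns, we have modulo $X$
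\[
[1 + y_1, v_1] \equiv 1 + \alpha, \qquad [v_2^{-1}, (1 + y_2)^{-1}] \equiv 1 + \beta,
\]
where $\alpha = y_1 x_1$ and $\beta = x_2 y_2$.
Moreover $\alpha^2 \equiv 0$ and $\alpha\beta \equiv \delta \tr r$, where $\delta = \kappa \lambda^2 E_0^4$.

Now $X$ annihilates $M'$.
We have $n \beta = 0$ because $\beta$ is a right multiple of $S_0$, and $\mu \delta \alpha = 0$ because $\mu \, q(r) = 0$.
Therefore
\[
n (1 + \alpha)(1 + \beta)(1 - \alpha) = (n + n\alpha + \mu \delta)(1 - \alpha) = n + \mu\delta,
\]
and $\delta$ is realized.
As $\kappa$ was arbitrary, $\fd$ contains $\lambda^2 E_0^4 \notin \fm$.

\emph{The ideal $\fd$ is everything.}
Suppose that its zero set $V \subseteq \Spec C_1$ is non-empty.
Raising $L'$ to the $k$th power induces a finite map $[k]$ from $\Spec C_1$ to itself.
Since $Z \times L'^k \cong Z \times L'$, an element lies in $\fd$ whenever its image under this substitution does.
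Hence $V \subseteq [k] V$.
Closed points come from characters of $\bL$ with values in finite fields.
So we can choose $k$ such that the image of every irreducible component of $V$ contains a closed point at which $L'$ is trivial.
A component of maximal dimension equals one of these images.
Thus $V$ contains a closed point at which $L'$ is trivial and $S$ vanishes, contradicting the previous step.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unit}]
Since $1 - d \in \tr R$, the images of $1$, $c$ and $\nu$ in $M$ are traces.
Apply Proposition~\ref{prop:move} to $(c, \nu)$, $(\nu, c)$, $(1, \nu)$ and $(\nu, 1)$, and let $Z'$ be the amalgam of the four admissible groups.
Write $R' = \Z[Z']$.
For a fixed invariant generator $n$ of $M' \oplus M'$, the automorphisms that send $n$ to $nv$ for some invariant unit $v$ form a group.
For $n = (c, \nu)$ and $n = (1, \nu)$ this group contains both elementary matrices, and hence $(m, m') \mapsto (m', -m)$.
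So invariant units move both $c$ and $1$ to $\nu$, and there is an invariant unit $v$ with $cv = 1$ in $M' = R'/dR'$.

The kernel of $R' \to M'$, $r \mapsto cr$, is therefore $v d R'$.
This is isomorphic to $R'$ because $vd$ is invariant and not a zero divisor.
As $R'$ is free over $R$, the kernel is also isomorphic to $R'_z$, by Proposition~\ref{prop:cocycle}(3).
The resulting isomorphism $R' \cong R'_z$ is left multiplication by a unit $u$ with $z_q \, q(u) = u$.
The cocycle $z$ is not a coboundary since $Z'$ is admissible.
Finally, replace $Z'$ by the subgroup generated by the $Q$-translates of the $z_q$ and of the supports of $u$ and $u^{-1}$.
\end{proof}

\begin{rmk}
The construction passes through wreath products, and we do not claim that $G_0$ and $G_1$ are finitely presented.
It has no bearing on the zero divisor conjecture in characteristic zero.
\end{rmk}

\end{document}
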